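\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ratl}{\dashrightarrow}
\newcommand{\vrho}{{\varrho}}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{conjecture}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{corollary}[subsection]{Corollary}
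\newtheorem{definition}[subsection]{Definition}
\newtheorem{Ex}[subsection]{Example}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\title[Coisotropic subvarieties with constant cycle fibers]{Existence of coisotropic subvarieties with constant cycle fibers on holomorphic symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Voisin's conjecture on the existence, in every codimension, of algebraically coisotropic subvarieties with constant cycle fibers for projective holomorphic symplectic manifolds of Picard number at least five which are either of known deformation type, or of arbitrary deformation type and of dimension at most $6$ or at least $20$. The main step is a theorem on rational equivalence along arbitrary singular fibers of a Lagrangian fibration.
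\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a projective holomorphic symplectic manifold of dimension $2n$. Thus $X$ is simply connected and its holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. We write $q$ for the Beauville--Bogomolov form. A subvariety is \emph{constant cycle} if all its points are rationally equivalent in $X$. Let $S_kX$ be the set of points whose rational equivalence class in $X$ has dimension at least $k$. It is a countable union of subvarieties. Voisin proved in \cite[Theorems 0.7 and 1.3]{Voi16} that $\dim S_kX\leq 2n-k$. She also proved that a subvariety $P\subset S_kX$ of dimension $2n-k$ is algebraically coisotropic: the kernel of $\sigma|_P$ is tangent to a rational fibration of $P$ by constant cycle subvarieties of dimension $k$. Her proposal for splitting the Bloch--Beilinson filtration on $\CH_0(X)$ rests on the existence of such subvarieties.

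\begin{conjecture}[{\cite[Conjecture 0.4]{Voi16}}]\label{conj}
One has $\dim S_kX=2n-k$ for $k=1,\ldots,n$.
\end{conjecture}

The conjecture is known for several kinds of manifolds with an explicit description. These include Hilbert schemes of $K3$ surfaces and Fano varieties of lines \cite{Voi16}, generalized Kummer varieties \cite{Lin16}, and moduli spaces of stable objects on $K3$ surfaces \cite{SYZ}. Moduli spaces on twisted $K3$ surfaces and on abelian surfaces are studied in \cite{CLZZ,MPP,CLZ}. By deforming isotropic fibers, Lehn and Pacienza \cite{LP} obtained the statement for each fixed $k$ along a divisor in the moduli spaces of $K3^{[n]}$ and Kummer type. For the case $k=1$ see \cite{CMP}. Without any assumption on the deformation type, Lin \cite{Lin} settled the case $k=n$ when $X$ has a Lagrangian fibration. We know of no result of this generality for $1<k<n$.

Our main result treats these intermediate codimensions. Recall that the \emph{generalized Fujiki constant} $C(c_{2k})$ is the deformation invariant defined by
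\begin{equation}\label{eq:fujiki}
\int_X c_{2k}(X)\,\alpha^{2n-2k}=C(c_{2k})\,q(\alpha)^{n-k}\qquad\text{for all }\alpha\in H^2(X,\C).
\end{equation}

\begin{thm}\label{thm:main}
Let $X$ be a projective holomorphic symplectic manifold of dimension $2n$ such that $\NS(X)$ contains a non-zero isotropic class, and let $1\leq k\leq n$. Then $\dim S_kX=2n-k$ in each of the following cases:
\begin{enumerate}
\item[(i)] $C(c_{2k})\neq0$;
\item[(ii)] $k\in\{1,2,n\}$;
\item[(iii)] $n\geq10$ and $b_2(X)\geq7$.
\end{enumerate}
\end{thm}

The constants $C(c_{2k})$ are positive in all known examples, and we deduce the following.

\begin{corollary}\label{cor:picard}
Suppose that $X$ has Picard number at least $5$. Then Conjecture \ref{conj} holds for $X$ if $X$ is of $K3^{[n]}$, generalized Kummer, OG6 or OG10 type, if $\dim X\leq6$, or if $\dim X\geq20$. In the first two cases it suffices that $\NS(X)$ contain a non-zero isotropic class.
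\end{corollary}

For the two infinite series this overlaps with the work on twisted moduli spaces quoted above. The main novelty lies in O'Grady's types and in the cases where the deformation type is arbitrary. We also obtain divisors in moduli which serve for all $k$ at once.

\begin{corollary}\label{cor:moduli}
Every moduli space of polarized holomorphic symplectic manifolds of known deformation type contains a countable union of divisors, dense in the classical topology, along which Conjecture \ref{conj} holds.
\end{corollary}

We do not prove Conjecture \ref{conj} in full. Our method needs an isotropic class, so it says nothing in Picard number one. In Picard number at least $5$ it leaves open the range $3\leq k\leq n-1$ for manifolds of unknown deformation type with $4\leq n\leq9$ and $C(c_{2k})=0$, should any exist.

By the recent proof of the SYZ conjecture \cite{EM,OAI1}, Theorem \ref{thm:main} reduces to the case of a Lagrangian fibration $f:X\to\P^n$. For $b\in\P^n$, consider the classes in the first homology of a nearby smooth fiber which are invariant under the local monodromy at $b$. Let $2\vrho(b)$ be the rank of the polarization on this subspace. For instance, $\vrho(b)=n$ if $X_b$ is smooth.

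\begin{thm}\label{thm:fibers}
Let $f:X\to\P^n$ be a Lagrangian fibration on a projective holomorphic symplectic manifold.
\begin{enumerate}
\item For every $b\in\P^n$, every point of $X_b$ lies on a constant cycle subvariety contained in $X_b$ and of dimension at least $n-\vrho(b)$.
\item If $C(c_{2k})\neq0$, then the closed set $\{b:\vrho(b)\leq n-k\}$ has dimension $n-k$.
\end{enumerate}
\end{thm}

Let us say a few words about the proofs. Part (2) comes from localizing an Euler class on the singular fibers (Section \ref{sec:loci}). The idea is that of Sawon's formula for the discriminant \cite{Saw} when $k=1$, and of Beauville's count of rational curves \cite{Bea} when $k=n$. Relations between Chern classes and the rank strata of $f$ were studied by Voisin in \cite{Voi23}.

Part (1) is the heart of the paper. Singular fibers have been classified in codimension one \cite{HO}, but no classification is available in general. An algebraic group acts on every fiber \cite{dCKS}, and its affine part has rational orbits. However, a fiber can be non-reduced everywhere \cite{Hel}, and then these orbits are too small. We compare $X_b$ instead with all the semi-abelian limits of smooth fibers over $b$. On each of them rational equivalence singles out an abelian quotient. We show that the $1$-forms on these quotients form a local system and that its monodromy is trivial (Section \ref{sec:cycles}). Case (iii) of Theorem \ref{thm:main}, and only that case, also uses a structure theorem of Fu, Wang and Zheng \cite{FWZ}.

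\section{Constant cycle subvarieties}\label{sec:cc}

We collect some facts in the spirit of Roitman \cite{Roi72}. Varieties are complex and quasi-projective. Fix a smooth projective variety $W$.

\begin{definition}
A \emph{cycle map} on a variety $Y$ is a map $c:Y(\C)\to\CH_0(W)_\Q$ obtained by composing a morphism from $Y$ to a smooth projective variety with the action of a correspondence. A subset of $Y$ is \emph{$c$-constant} if $c$ is constant on it. The \emph{rank} of $Y$ is the least $s$ such that $c(Y)$ is covered by the images of countably many cycle maps on varieties of dimension at most $s$.
\end{definition}

The locus where two cycle maps agree is a countable union of closed subsets, and the same holds in smooth projective families \cite[Lemma 3.2]{Voi14}. In particular, two cycle maps which agree on a dense open subset are equal. We use these facts freely.

\begin{lemma}\label{lem:rank}
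Let $Y$ be irreducible, of dimension $m$ and rank $s$.
\begin{enumerate}
\item If $Y$ is projective, every point lies on a $c$-constant subvariety of dimension $m-s$.
\item There is a dominant rational map $p:Y\ratl Q$ with $\dim Q=s$ whose general fibers are irreducible and $c$-constant. Every irreducible $c$-constant subvariety through a very general point lies in the closure of the fiber through that point.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $c$ to a projective compactification $\bar Y$. The irreducible $c$-constant subvarieties of $\bar Y$ form countably many irreducible families, and a very general point lies only on members of covering families. Let $o$ be the largest dimension of a member of a covering family. Passing to limits, every point of $\bar Y$ lies on a $c$-constant subvariety of dimension $o$. Hence $c$ takes all its values on a linear section of dimension $m-o$, and $s\leq m-o$.

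Conversely, there is a cycle map $c'$ on a variety $Y'$ of dimension at most $s$ such that a component of $\{(y,y'):c(y)=c'(y')\}$ dominates $Y$. Cut this component down until it is generically finite over $Y$. Its fibers over $Y'$ then give a covering family of $c$-constant subvarieties of dimension at least $m-s$. Thus $o=m-s$, which proves (1).

Let $y$ be very general, and let $F,F'$ be irreducible $c$-constant subvarieties through $y$ with $\dim F=o$. The evaluation map of a family containing $F$ is flat over $y$. So $F$ belongs to an irreducible subfamily whose members meet $F'$ and cover a dense subset of it. Their union is irreducible and $c$-constant, so it has dimension $o$ by maximality. Hence $F'\subset F$, and (2) follows.
\end{proof}

\begin{lemma}\label{lem:group}
Let $c$ be a cycle map of rank $s$ on a semi-abelian variety $G$, invariant under translation by torsion points. Then the group $\Sigma$ of all translations preserving $c$ is a countable union of cosets of a connected algebraic subgroup $K$ of codimension $s$. The fibration of Lemma \ref{lem:rank} is $G\to G/K$, and $G/K$ is an abelian variety.
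\end{lemma}
\begin{proof}
The foliation $\ker dp$ is invariant under the Zariski dense group of torsion translations, hence under all translations. Its leaves are algebraic, so they are the cosets of an algebraic subgroup $K\subset\Sigma$. The group $\Sigma$ is a countable union of irreducible subvarieties. A very general translate of each of them is $c$-constant, and so lies in a coset of $K$. Finally, the cosets of the maximal torus are rational, hence $c$-constant, so $K$ contains this torus.
\end{proof}

The next two lemmas allow us to change the manifold.

\begin{lemma}\label{lem:birational}
If $X$ and $X'$ are birational projective holomorphic symplectic manifolds, then $\dim S_kX=\dim S_kX'$.
\end{lemma}
\begin{proof}
Identify $\CH_0(X)$ with $\CH_0(X')$. Let $Y\subsetneq X$ be irreducible. On a common resolution, take the divisor $D$ obtained by blowing up the generic point of $Y$, and let $Y'$ be its image in $X'$. The log discrepancy of $D$ over $X$ is $\codim Y$. It is the same over $X'$, because both canonical bundles are trivial, and there it is at least $\codim Y'$. Thus $\dim Y'\geq\dim Y$. Moreover, the points of $Y$ and of $Y'$ represent the same classes. Apply this first to constant cycle subvarieties and then to subvarieties of $S_kX$. We get $\dim S_kX'\geq\dim S_kX$ and conclude by symmetry.
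\end{proof}

\begin{lemma}\label{lem:specialization}
Consider a projective family of holomorphic symplectic manifolds over a connected complex manifold. If $\dim S_kX_t=2n-k$ for very general $t$, then this holds for all $t$.
\end{lemma}
\begin{proof}
Locally the family is pulled back from a Hilbert scheme. So fiberwise rational equivalence of points is a countable union of closed subsets of the relative square. By properness and semicontinuity of fiber dimension, $\bigcup_tS_kX_t$ is a countable union of closed analytic subsets. For the same reason, so is the set of $t$ with $\dim S_kX_t\geq2n-k$. The claim follows from Baire's theorem.
\end{proof}

\section{Description of the degeneracy loci}\label{sec:loci}

Let $f:X\to B=\P^n$ be a Lagrangian fibration. It is equidimensional \cite{Mat00}, hence flat. We denote by $U\subset B$ the locus of smooth fibers, by $\Delta$ its complement, by $\ell$ the pull-back of the hyperplane class, and by $h$ an ample class on $X$. Put $\V=R^1f_*\C|_U$. The polarization $h$ identifies $\V$ with the first homology of the fibers.

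The local invariants of $\V$ form a constructible sheaf whose generization maps are injective and preserve the polarization. Hence the sets
$$
B_r=\{b\in B:\vrho(b)\leq r\}
$$
are Zariski closed.

A local holomorphic $1$-form $\xi$ on $B$ determines a vector field $v_\xi$ by $\iota_{v_\xi}\sigma=f^*\xi$. These vector fields are tangent to the fibers and commute with each other.

\begin{proposition}\label{prop:torus}
Let $O$ be a small ball around $b\in B$. A compact torus $T$ of real dimension $2\vrho(b)$ acts on $f^{-1}(O)$ with finite stabilizers. The action is generated by vector fields $v_\xi$ and preserves $f$ and $\sigma$.
\end{proposition}
\begin{proof}
Choose invariant classes $\gamma_1,\ldots,\gamma_{2\vrho(b)}\in H_1(X_t,\Z)$ on whose span $h$ is non-degenerate. By the local invariant cycle theorem \cite[6.2.9]{BBD}, the class $h(\gamma_i,\cdot)$ extends to a class $u_i\in H^1(f^{-1}(O),\Q)$. By \cite{Mat05}, the map $\xi\mapsto\iota_{v_\xi}h$ is an isomorphism $\Omega^1_B\to R^1f_*\sO_X$. So the image of $u_i$ in $R^1f_*\sO_X$ defines a holomorphic form $\xi_i$ on $O$.

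On a smooth fiber, $v_{\xi_i}$ is the constant vector field given by the period $\gamma_i$. Its flow at time $1$ is therefore the identity over $O\cap U$, hence over $O$. The flow at time $t$ pulls $\sigma$ back to $\sigma+t\,f^*d\xi_i$, so $d\xi_i=0$. We obtain an action of $T=(S^1)^{2\vrho(b)}$ preserving $f$ and $\sigma$.

All orbit maps $T\to f^{-1}(O)$ are homotopic. Those in a smooth fiber pull the $u_i$ back to a basis of $H^1(T,\Q)$. Hence no stabilizer contains a circle.
\end{proof}

For a proper morphism $g:M\to\Pi$ of smooth varieties, put
$$
\Crit(g)=\{(b,\xi)\in T^*\Pi:\ \xi\circ dg_x=0\text{ for some }x\in g^{-1}(b)\}.
$$
This is a closed conic subvariety, and by its definition the Liouville form vanishes on it. In particular, $\dim\Crit(g)\leq\dim\Pi$.

\begin{proposition}\label{prop:chern}
If $C(c_{2k})\neq0$, then $\dim B_{n-k}\geq n-k$.
\end{proposition}
\begin{proof}
Put $r=n-k$ and let $\Pi\subset B$ be a general linear subspace of dimension $k$. We have to show that $\Pi$ meets $B_r$. The variety $M=f^{-1}(\Pi)$ is smooth of dimension $2k+r$. Write $g=f|_M$.

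The form $\sigma$ identifies the conormal bundle $g^*\sO(-1)^{\oplus r}$ of $M$ with a subbundle $\sC\subset T_M$ which is killed by $dg$. The annihilator $\sW\subset\Omega^1_M$ of $\sC$ has rank $2k$ and contains the image of $g^*\Omega^1_\Pi$. We have
$$
c(\sW^\vee)=c(X)\,(1-\ell^2)^{-r}\big|_M .
$$
As $q(\ell)=0$, polarizing \eqref{eq:fujiki} gives $\int_Xc_{2k-2j}(X)\,\ell^{r+2j}h^r=0$ for $j>0$. It follows that
\begin{equation}\label{eq:euler}
\int_Mc_{2k}(\sW)\,h^r=\int_Xc_{2k}(X)\,\ell^rh^r=\binom{2r}{r}^{-1}C(c_{2k})\,\bigl(2q(\ell,h)\bigr)^r\neq0 .
\end{equation}

Choose a $C^\infty$ section $\xi$ of $T^*\Pi$ transverse to a stratification of $\Crit(g)$. By dimension it meets $\Crit(g)$ over finitely many points $b_i$ only. The section $g^*\xi$ of $\sW$ has no zeros outside the fibers over these points. Thus $c_{2k}(\sW)$ is a sum of localized Euler classes
$$
\epsilon_i\in H_c^{4k}(M_i,\Q),
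$$
where $M_i$ is the preimage of a small ball around $b_i$.

The torus $T_i$ of Proposition \ref{prop:torus} acts on $M_i$ and on $\sW$, and it fixes $g^*\xi$. Therefore $\epsilon_i$ lifts to the equivariant cohomology group
$$
H^{4k}_{T_i,c}(M_i,\Q)=H^{4k}_c(M_i/T_i,\Q).
$$
The quotient has real dimension $4k+2r-2\vrho(b_i)$, so $\epsilon_i=0$ if $\vrho(b_i)>r$. By \eqref{eq:euler}, some $b_i$ lies in $B_r$.
\end{proof}

We shall need a second criterion.

\begin{proposition}\label{prop:hyperplanes}
Suppose that the period map of $f$ is generically finite and that all divisorial components of $\Delta$ are hyperplanes. Then $\dim B_{n-k}\geq n-k$ for all $k$.
\end{proposition}
\begin{proof}
The hyperplanes have no common point. Otherwise a general line through that point would meet $\Delta$ nowhere else, and the period map would be constant along it. So $k$ of them cut out a linear space $Z$ of dimension $n-k$.

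The set $\Crit(f)$ contains a non-zero covector over every point of $\Delta$. Since the Liouville form vanishes on it, it contains the conormal bundle of each of our hyperplanes. Hence for $b\in Z$ there are independent covectors $\xi_1,\ldots,\xi_k\in T_b^*B$ such that each $v_{\xi_i}$ has a zero on $X_b$.

Let $G$ be the Zariski closure, in the identity component of the automorphism group of $(X_b)_{\rm red}$, of the flows of all the $v_\xi$. It is connected and commutative. Let $L$ be its maximal connected affine subgroup. As $X_b$ is connected, stabilizers of points are affine, so $v_{\xi_i}\in\Lie L$. Thus the image of $T_b^*B$ in $\Lie(G/L)$ has complex dimension at most $n-k$.

By Borel's fixed point theorem every element of $\Lie L$ has a zero. So the Lie algebra of the torus of Proposition \ref{prop:torus} injects into that image. Hence $\vrho(b)\leq n-k$ on $Z$.
\end{proof}

\section{Zero-cycles on singular fibers}\label{sec:cycles}

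We keep the notation of Section \ref{sec:loci} and fix a point $b\in B$.

\subsection{Preparations}\label{sec:prep}

Let $A\to U$ be the abelian scheme of translations of the smooth fibers, and let $\bar A$ be a smooth projective compactification. From now on cycle maps take values in $\CH_0(\bar A)_\Q$. A rational map from a smooth variety to $\bar A$ defines a cycle map, which we always denote by $c$.

Since $f$ is projective, the torsor $f^{-1}(U)$ has finite order $d$. Dividing by the $d$-torsion gives a finite \'etale map $\psi:f^{-1}(U)\to A$, and hence a cycle map on $X$. Torsion translations act trivially on zero-cycles with rational coefficients of an abelian variety. Therefore, on such zero-cycles,
\begin{equation}\label{eq:isogeny}
\psi^*\psi_*=d^{2n},\qquad [m]^*[m]_*=m^{2n},
\end{equation}
where $[m]$ is multiplication by $m$ on $A$. The group $\CH_0(X)$ is torsion free \cite{Roi80}. So two points of $X$ are rationally equivalent if and only if they have the same image under $c$. We let $s$ be the rank of $X_b$. Our aim is to prove that $s\leq\vrho(b)$.

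Let $U'\to U$ be a connected \'etale Galois cover, with group $\Gamma$, which trivializes $A[3]$. Extend it to a $\Gamma$-invariant morphism $\pi:B'\to B$, where $B'$ is smooth and projective and $\Delta'=B'\setminus U'$ has simple normal crossings. The pull-back of $A$ extends uniquely to a semi-abelian scheme $\sG\to B'$ \cite[Chapter V, \S6]{FC}, on which $\Gamma$ acts. The rational map $\sG\ratl\bar A$ gives a $\Gamma$-invariant cycle map with $c\circ[m]=[m]_*\circ c$. By \eqref{eq:isogeny}, it is invariant under torsion translations in every fiber. Put $E=\pi^{-1}(b)$.

\begin{lemma}\label{lem:samerank}
For every irreducible subvariety $E'\subset E$, the variety $\sG_{E'}$ has rank $s$. In particular, $\sG_e$ has rank $s$ for every $e\in E$.
\end{lemma}
\begin{proof}
Let $a\in\sG_E$. Take a curve through $a$ whose generic point lies over $U'$. After a finite cover, its image in $A$ lifts through $\psi$ to a curve in $X$. The limit point $x\in X_b$ satisfies $c(x)=c(a)$. Thus $c(\sG_E)\subset c(X_b)$.

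Conversely, let $e\in E$ and $x\in X_b$. Choose a smooth pointed curve $(C,0)\to(B',e)$ whose generic point maps to $U'$. As $X\times_BC$ is flat over $C$, after a finite base change it has a section through $x$ near $0$. Under $\psi$ this gives a rational section of $\sG\times_{B'}C$. This group scheme is the identity component of the N\'eron model of its generic fiber. So some multiple $m$ of the section extends across $0$, with value $a\in\sG_e$. Then $c(x)=m^{-2n}[m]^*c(a)$. Hence $s$ is at most the rank of $\sG_e$.
\end{proof}

For $e\in E$, let $K_e\subset\Sigma_e\subset\sG_e$ be the groups of Lemma \ref{lem:group}. Let
$$
F_e\subset(\Lie\sG_e)^\vee
$$
be the annihilator of $\Lie K_e$. It is the space of $1$-forms on the abelian variety $\sG_e/K_e$, and it has dimension $s$ for every $e$.

\begin{lemma}\label{lem:continuous}
The map $e\mapsto F_e$ has a closed algebraic graph in the Grassmann bundle over $E$. In particular, it is continuous.
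\end{lemma}
\begin{proof}
The union of the $\Sigma_e$ is a countable union of closed subsets $Y_j\subset\sG_E$. One has $K_e\subset Y_j$ if and only if $Y_j\cap\sG_e$ has dimension at least $n-s$ at the origin. This is a closed condition on $e$, and each $e$ satisfies it for some $j$. So on each irreducible component of $E$ it holds everywhere for one $j$.

Over this component, $\Lie K_e$ is the only subspace of dimension $n-s$ whose exponential lies in $Y_j$. This is a closed analytic condition on the Grassmann bundle, which is projective.
\end{proof}

We recall the local description of periods, see \cite{Sch} and \cite[Chapters III and IV]{FC}. Take a polydisc in $B'$ centered at $e\in E$, with coordinates $w_i$ such that $\Delta'=\{w_1\cdots w_l=0\}$. Let $\mathsf H$ be the first integral homology of a smooth fiber. The local monodromies are $1+N_i$, with $N_iN_j=0$. Each $\gamma\in\mathsf H$ defines a multivalued section of $\Lie\sG$ of the form
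$$
\gamma(w)=\hat\gamma(w)+\sum_{i=1}^l\frac{\log w_i}{2\pi\sqrt{-1}}\,(N_i\gamma)(w).
$$
Here $\hat\gamma$ and $N_i\gamma$ are holomorphic on the polydisc, and the $\hat\gamma(w)$ span $\Lie\sG_w$. The vector $(N_i\gamma)(w)$ lies in the kernel of $\exp$, and it is tangent to the maximal torus of $\sG_w$ when $w_i=0$.

For a point $e'\in E$ of the polydisc, put $I=\{i\leq l:w_i(e')=0\}$. After choosing logarithms, define the \emph{limit period}
$$
\gamma_{e'}=\hat\gamma(e')+\sum_{i\notin I}\frac{\log w_i(e')}{2\pi\sqrt{-1}}\,(N_i\gamma)(e')\ \in\Lie\sG_{e'}.
$$

\begin{lemma}\label{lem:shift}
For every $\gamma\in\mathsf H$ one has $\exp(\gamma_{e'})\in\Sigma_{e'}$.
\end{lemma}
\begin{proof}
Restrict to the disc through $e'$ on which $w_i=t$ for $i\in I$ and the other coordinates are constant. There
$$
\gamma(t)=\mu(t)+\frac{\log t}{2\pi\sqrt{-1}}\,\nu(t),
$$
where $\mu$ and $\nu$ are holomorphic, $\mu(0)=\gamma_{e'}$, $\exp\nu=0$, and $\nu(0)$ is tangent to the maximal torus.

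Let $a(t)$ be any holomorphic section of $\Lie\sG$ on the disc, and put $t=t_1t_2$. The expressions
$$
\exp\Bigl(a(t)+\frac{\log t_1}{2\pi\sqrt{-1}}\,\nu(t)\Bigr),\qquad
\exp\Bigl(a(t)-\mu(t)-\frac{\log t_2}{2\pi\sqrt{-1}}\,\nu(t)\Bigr)
$$
are single valued and holomorphic for $t_1\neq0$ and for $t_2\neq0$ respectively. They agree for $t_1t_2\neq0$, since their arguments differ by a period. So they define a holomorphic map from a bidisc minus the origin to $\sG$.

This map extends meromorphically to a smooth projective compactification of $\sG$. After finitely many point blow-ups it becomes holomorphic, and the two axes are joined by a chain of rational curves. The axes map into the cosets of the maximal torus through $\exp a(0)$ and through $\exp(a(0)-\gamma_{e'})$. Hence $c$ takes the same value at these two points. Since $a(0)$ is arbitrary, the lemma follows.
\end{proof}

Pairing with limit periods embeds $F_{e'}$ in $\Hom(\mathsf H,\C)$. Call its image $\F_{e'}$. The forms in $F_{e'}$ vanish on the maximal torus, so $\F_{e'}$ is killed by $N_i$ for $i\in I$. For the same reason $\F_{e'}$, viewed as a space of flat sections of $\pi^*\V$ near $e'$, does not depend on the coordinates. We have thus defined an $s$-dimensional subspace of the stalk of $j_*\pi^*\V$ at each point of $E$, where $j:U'\to B'$ is the inclusion.

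\begin{proposition}\label{prop:flat}
The spaces $\F_e$ are the stalks of a locally constant subsheaf $\F$ of $(j_*\pi^*\V)|_E$.
\end{proposition}
\begin{proof}
Let $E'$ be an irreducible component of $E$. Choose a smooth dense open subset $E^\circ\subset E'$ which lies in one stratum of $(B',\Delta')$ and over which the $F_e$ form a holomorphic bundle.

We first show that $\F$ is locally constant on $E^\circ$. Let $t$ denote local coordinates on $E^\circ$. View a local frame of the bundle $F$ as a fiberwise linear map $z:\Lie\sG|_{E^\circ}\to\C^s$. By Lemma \ref{lem:samerank}, the fibration $p$ of $\sG_{E'}$ given by Lemma \ref{lem:rank} has a base of dimension $s$. On a very general fiber $\sG_e$ it induces the foliation by cosets of $K_e$. Hence the pull-back of $\ker dp$ under $\exp$ is defined by a unique $\C^s$-valued form
$$
dz-\beta,
$$
where $\beta$ is a combination of the $dt_i$ with meromorphic coefficients.

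Let $\lambda$ be a local holomorphic section of $\Lie\sG|_{E^\circ}$ such that $\exp\lambda(e)\in\Sigma_e$ for all $e$. Translation by $\exp\lambda$ preserves $c$. It takes a germ of a fiber of $p$ to a connected $c$-constant manifold, which by Baire's theorem lies in an irreducible $c$-constant subvariety. By Lemma \ref{lem:rank}(2), the translation therefore preserves $\ker dp$. Taking $\lambda$ in $\Lie K$, we see that $\beta$ depends only on $(z,t)$. For general $\lambda$ we get
\begin{equation}\label{eq:functional}
\beta\bigl(z+z(\lambda),t\bigr)=\beta(z,t)+d\,z(\lambda).
\end{equation}

This applies to all sections of $\ker(\exp)\otimes\Q$. For fixed $t$ their images are dense in $\C^s$, because $\sG_e/K_e$ is compact. So $\partial\beta/\partial z$ does not depend on $z$, that is, $\beta=M(t)z+\beta_0(t)$. Now \eqref{eq:functional} reads $d\,z(\lambda)=M\,z(\lambda)$. By Lemma \ref{lem:shift}, this equation holds for all limit periods. Thus the $s\times2n$ matrix $P=(z(\gamma_t))$, with $\gamma$ running through a basis of $\mathsf H$, satisfies $dP=MP$. Its row space $\F_t$ is therefore constant.

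Next let $e\in E'$ be arbitrary, and work in a polydisc centered at $e$. Let $\hat\F_{e'}$ be the image of $F_{e'}$ under pairing with the $\hat\gamma(e')$. It is single valued, it is continuous by Lemma \ref{lem:continuous}, and
\begin{equation}\label{eq:untwist}
\hat\F_{e'}=\F_{e'}\circ\exp\Bigl(-\sum_{i\notin I}\frac{\log w_i(e')}{2\pi\sqrt{-1}}N_i\Bigr).
\end{equation}
Fix a local analytic branch $E''$ of $E'$ at $e$. On the universal cover of the connected manifold $E''\cap E^\circ$, the space $\F_{e'}$ is a constant subspace $\F'$.

Take a holomorphic disc in $E''$ centered at $e$ whose other points lie in $E^\circ$. On it $w_i=t^{m_i}u_i(t)$ for $i\notin I$, with units $u_i$. Since \eqref{eq:untwist} is single valued, $\F'$ is stable under $\exp(\sum m_iN_i)$, hence under $\sum m_iN_i$. So on this disc we may replace $w_i$ by $u_i$ in \eqref{eq:untwist}. Letting $t$ tend to $0$ gives
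$$
\F_e=\hat\F_e=\F'\circ\exp\Bigl(\sum a_iN_i\Bigr)
$$
for some $a_i\in\C$. But $\F_e$ is killed by all the $N_i$, so $\F'=\F_e$.

By \eqref{eq:untwist} we now have $\hat\F_{e'}=\F_e$ on $E''\cap E^\circ$, and by continuity on all of $E''$. Using \eqref{eq:untwist} once more gives $\F_{e'}=\F_e$ on $E''$.
\end{proof}

\subsection{Proof of the main results}\label{sec:proofs}

We can now bound the rank of a fiber.

\begin{thm}\label{thm:rank}
The rank $s$ of $X_b$ is at most $\vrho(b)$.
\end{thm}
\begin{proof}
As $E$ is compact, $\F$ extends to a $\Gamma$-stable locally constant subsheaf of $j_*\pi^*\V$ over $\pi^{-1}(O)$, for a small ball $O$ around $b$. It descends to a local subsystem $\F_0\subset\V|_{O\cap U}$. We claim that $\F_0$ has trivial monodromy.

We may assume that every irreducible component of $\Delta\cap O$ contains $b$. The group $\pi_1(O\cap U)$ is normally generated by the meridians of the divisorial components. Let $D$ be such a component and let $D'\subset\pi^{-1}(O)$ be an irreducible divisor mapping onto it. The meridian of $D$ acts on $\F_0$ as a generator $g$ of the inertia group of $D'$ acts on $\F|_{D'}$. Choose $e\in D'\cap E$. Since $D'$ is connected, it suffices to show that $g$ acts trivially on $F_e$, that is, on $R=\sG_e/K_e$.

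The meridian fixes a subspace of $\V$ of dimension at least $2n-2$. Indeed, the smooth group scheme acting on $X$ is $\delta$-regular, so over a general point of $D$ it has an abelian quotient of dimension at least $n-1$ (\cite{dCKS}, see also \cite{HO}). Along $D'$, the canonical extension of $\pi^*\V$ has graded pieces $\Lie\sG$ and $(\Lie\sG)^\vee$, and $g$ acts on it with the eigenvalues of the meridian. Thus $g$ has at most one eigenvalue different from $1$ on $\Lie\sG_e$.

Suppose that $g$ acts non-trivially on $R$. Then $C=(g-1)R$ is an elliptic curve, $g$ acts on it as a non-trivial automorphism, and $R=C+R^g$. Let $a\in R^g$. As $c$ is $g$-invariant, its restriction to the preimage of $a+C$ in $\sG_e$ factors through $C/\langle g\rangle\cong\P^1$. A cycle map on an irreducible variety which factors through $\P^1$ is constant, as one sees by restricting it to a curve dominating $\P^1$. Hence $c$ is invariant under the preimage of $C$ in $\sG_e$. This contradicts the definition of $K_e$ and proves the claim.

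It follows that $\F_0$ and its complex conjugate consist of local invariants at $b$. Now $\F_e$ lies in the weight $\leq1$ part of the limit mixed Hodge structure at $e$. It maps injectively into the $(1,0)$-part of the graded piece of weight one, which is the first cohomology of the abelian quotient of $\sG_e$. This graded piece is polarized by $h$ \cite{Sch}. So $h$ has rank $2s$ on $\F_0+\overline{\F}_0$, and $\vrho(b)\geq s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibers}]
Part (1) follows from Theorem \ref{thm:rank} and Lemma \ref{lem:rank}(1), applied to the components of $X_b$. It shows that
\begin{equation}\label{eq:inclusion}
f^{-1}(B_{n-k})\subset S_kX .
\end{equation}
Voisin's bound $\dim S_kX\leq2n-k$ then gives $\dim B_{n-k}\leq n-k$. Part (2) follows from this and Proposition \ref{prop:chern}.
\end{proof}

To pass from isotropic classes to fibrations we use two recent theorems. A non-trivial nef isotropic line bundle on a compact K\"ahler holomorphic symplectic manifold is semiample and defines a Lagrangian fibration \cite{EM,OAI1}. The base of this fibration is $\P^n$ (\cite{OAI2,Liu}, see also \cite[\S2.1]{FWZ}). The following consequence is standard.

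\begin{lemma}\label{lem:syz}
If $\NS(X)$ contains a non-zero isotropic class, then $X$ is birational to a projective holomorphic symplectic manifold with a Lagrangian fibration over $\P^n$.
\end{lemma}
\begin{proof}
Choose an isotropic class $\ell\in\NS(X)$ for which $q(\ell,h)$ is positive and minimal. Then $q(\ell,D)\geq0$ for every prime divisor $D$. Otherwise $q(D)<0$, and the reflection in $D$, which is integral \cite{Mar}, would decrease $q(\ell,h)$.

On a very general deformation of $(X,\ell)$, the class $\ell$ spans the rational N\'eron--Severi group and is nef \cite{Huy}, hence semiample. By semicontinuity, a multiple of $\ell$ is effective on $X$.

The minimal model program for $\ell$ terminates \cite{LP2}. It contracts no divisor $D$, since the contracted curves would have class a positive multiple of $q(D,\cdot)$ \cite{Mar}. Its flops preserve smoothness \cite{Nam}. On the final model $\ell$ is nef, and the theorems above apply.
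\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, cases (i) and (ii)]
By Lemmas \ref{lem:syz} and \ref{lem:birational}, we may assume that $X$ has a Lagrangian fibration over $\P^n$. Case (i) follows from Theorem \ref{thm:fibers} and \eqref{eq:inclusion}.

The case $k=n$ is Lin's theorem \cite{Lin}. In our notation, the zero section of $A$ is rational, so its preimage under $\psi$ is constant cycle. The constant $C(c_2)$ is always positive. We have $b_2(X)\geq4$, since the Picard number is at least $2$. For $n\geq3$ and $b_2(X)\geq4$, the constant $C(c_4)$ is positive by \cite[\S2]{BS}. This proves (ii).
\end{proof}

For case (iii) we quote the following results of \cite{FWZ}. Via $\sigma$, we identify $T_x\P^n$ with the space of invariant $1$-forms on $A_x$.

\begin{thm}[Fu--Wang--Zheng]\label{thm:fwz}
Let $n\geq10$ and $b_2(X)\geq7$, and let $f$ be very general among its deformations preserving an ample class. Let $x\in U$ be very general.
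\begin{enumerate}
\item[(a)] The period map of $f$ is generically finite and $A_x$ is simple.
\item[(b)] There are a finite group $H$, a lattice $\Lambda$ with an action of $H$, and a Galois cover with group $H$ of a dense open set of lines in $\P^n$. Call the points of this cover marked lines. Each $\lambda\in\Lambda$ gives a section of $A$ over $L\cap U$ which depends algebraically on the marked line $L$.
\item[(c)] The marked lines through $x$ form a dense open subset of an irreducible $H$-cover $\pi_x:D_x\to\P(T_x\P^n)$. Evaluation at $x$ gives morphisms $e_\lambda:D_x\to A_x$, additive in $\lambda$, with $e_{g\lambda}(gz)=e_\lambda(z)$. For $\lambda\neq0$, the image of $(e_\lambda,\pi_x)$ is the projectivized conormal variety of $Z_\lambda=e_\lambda(D_x)$.
\item[(d)] If $\Delta$ has a divisorial component of degree at least $2$, then some $Z_\lambda$ is a curve.
\end{enumerate}
\end{thm}

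In \cite{FWZ}, part (a) is contained in Lemma 2.2 and Proposition 2.4, and parts (b) and (c) in Lemmas 3.1--3.3 and Proposition 3.4. Part (d) is proved in Lemmas 4.6 and 4.7 and Proposition 4.8. At that stage the hypothesis $b_2\geq23$ of their main argument serves to produce a component of degree at least $2$.

\begin{proof}[Proof of Theorem \ref{thm:main}, case (iii)]
As before, we may assume that $X$ has a Lagrangian fibration. It deforms with the classes $\ell$ and $h$ \cite{Mat16}. By Lemma \ref{lem:specialization}, we may therefore assume that Theorem \ref{thm:fwz} applies. If all divisorial components of $\Delta$ are hyperplanes, we conclude by Proposition \ref{prop:hyperplanes} and \eqref{eq:inclusion}.

Otherwise $Z=Z_\mu$ is a curve for some $\mu\in\Lambda$. Let $z\in D_x$ be general and put $[\xi]=\pi_x(z)$. By (c), the points $e_{g\mu}(z)$, for $g\in H$, are all the smooth points of $Z$ at which $\xi$ vanishes on the tangent line. As $A_x$ is simple, the Gauss image of $Z$ is a non-degenerate irreducible curve. A general hyperplane section of such a curve spans the hyperplane. So there are $\mu_1,\ldots,\mu_{n-1}\in H\mu$ such that tangent vectors $\tau_i$ to $Z$ at the points $e_{\mu_i}(z)$ form a basis of $\ker\xi$.

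Identify $T_zD_x$ with $T_x\P^n/\C\xi=(\ker\xi)^\vee$. By (c), the fiber of $e_{\mu_i}$ through $z$ maps to the hyperplane defined by $\tau_i$. Hence $de_{\mu_i}$ is a non-zero multiple of $\tau_i\otimes\tau_i$. Put $r=n-k$ and $\lambda=\mu_1+\cdots+\mu_r$. Then $de_\lambda$ has rank $r$ at $z$. Since $Z_\lambda$ lies in the sum of $r$ copies of $Z$, it has dimension exactly $r$.

As $\Lambda$ is countable, one $\lambda$ works for general $x$. The corresponding varieties $Z_\lambda$ sweep out a subvariety $P\subset A$ of dimension $n+r=2n-k$. For a general point $a\in P$ over $x$, the fiber $e_\lambda^{-1}(a)$ gives a $(k-1)$-dimensional family of marked lines through $x$. The sections given by $\lambda$ over these lines are rational curves through $a$, and their union has dimension $k$. Thus $a$ lies on a $c$-constant subvariety of dimension $k$. By \S\ref{sec:prep}, the closure of $\psi^{-1}(P)$ is contained in $S_kX$.
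\end{proof}

\section{Examples and final remarks}\label{sec:examples}

\begin{Ex}\label{ex:series}
Put $\vartheta=t\frac{d}{dt}$ and $\Phi=\sum_{m\geq1}m\,\sigma_1(m)\,t^m$, where $\sigma_1(m)$ is the sum of the divisors of $m$. By \cite[\S4]{COT}, for fixed $r$ the constants of the Hilbert schemes $K3^{[n]}$ and of the generalized Kummer manifolds of dimension $2n$ are given respectively by
\begin{align*}
\sum_{n\geq r}C(c_{2n-2r})\,t^n&=\frac{(2r)!}{r!\,2^r}\,\Phi^r\prod_{m\geq1}(1-t^m)^{-24},\\
\sum_{n\geq r}C(c_{2n-2r})\,t^{n+1}&=\frac{(2r)!}{(r+1)!\,2^r}\,\vartheta^2\bigl(\Phi^{r+1}\bigr).
\end{align*}
All of them are positive. It is observed in \cite{COT} that the first series, up to its constant factor, counts curves of genus $r$ on a $K3$ surface through $r$ points. This agrees with the localization of \eqref{eq:euler} on $\Pi\cap B_r$.
\end{Ex}

\begin{Ex}\label{ex:OG}
By \cite[\S4]{BS}, the constants $C(c_2),C(c_4),C(c_6)$ of OG6 are
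$$
288,\quad 480,\quad 1920,
$$
and the constants $C(c_2),\ldots,C(c_{10})$ of OG10 are
$$
5040,\quad13500,\quad26460,\quad49770,\quad176904 .
$$
\end{Ex}

\begin{proof}[Proof of Corollary \ref{cor:picard}]
If the Picard number is at least $5$, then $\NS(X)$ has an isotropic vector by Meyer's theorem, and $b_2(X)\geq7$. The three cases follow from the three cases of Theorem \ref{thm:main}, together with Examples \ref{ex:series} and \ref{ex:OG}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moduli}]
Let $h$ be the polarization. The lattice $H^2(X,\Z)$ is indefinite of rank at least $7$, so it contains an isotropic class $\ell$ with $q(\ell,h)\neq0$. The Hodge locus of $\ell$ is a non-empty divisor in the period domain of $h^\perp$. Its translates under $\operatorname{SO}(h^\perp)(\Q)$ are again Hodge loci of isotropic classes. They are dense, because this group is dense in the real one. The period map is a local isomorphism, so Corollary \ref{cor:picard} gives the claim.
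\end{proof}

\begin{remark}
Suppose that $X$ has a Lagrangian fibration and that $C(c_{2k})\neq0$. By Theorem \ref{thm:fibers}, a positive multiple of $\ell^k\in\CH^k(X)$ is represented by an effective cycle supported in $S_kX$. Consequently $\ell^k\cdot\CH_k(X)_\Q$ lies in the step $S_k\CH_0(X)_\Q$ of Voisin's filtration, which is generated by the points of $S_kX$.
\end{remark}

\begin{remark}
We do not know whether $C(c_{2k})$ can vanish. If it cannot, then Conjecture \ref{conj} holds whenever $\NS(X)$ contains a non-zero isotropic class. Some global input is needed in Theorem \ref{thm:fibers}(2). For the $\operatorname{SL}_2$ Hitchin system of a curve of genus $g$, the abelian part of a fiber has dimension $0$ or at least $g-1$. So a maximally degenerate fiber does not force the intermediate strata to appear nearby.
\end{remark}

\end{document}
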